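\documentclass[11pt]{article}

\usepackage{amssymb, amsfonts, amsmath}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Lev}{\mathcal{L}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\dbar}{\overline{\partial}}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{proposition}[theorem]{\bf Proposition}

\begin{document}

\title{The bottom of the spectrum, mean exit time and compactness of the $\dbar$-Neumann operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\geq 2$ we construct a smoothly bounded pseudoconvex domain in $\C^n$ whose $\dbar$-Neumann operators are all compact, although its boundary fails Catlin's property $(P_q)$ for every $q\leq n-1$. The domain has McNeal's property $(\widetilde P)$, which is therefore strictly weaker than Catlin's. We also prove that compact sets of zero $2q$-dimensional Hausdorff measure have property $(P_q)$, extending results of Sibony, Boas and Zhang.
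\end{abstract}

\section{Introduction}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with smooth boundary and let $\Box=\dbar\,\dbar^{*}+\dbar^{*}\dbar$ be the complex Laplacian on square integrable $(0,q)$-forms, $1\leq q\leq n$. It is self-adjoint and has a bounded inverse $N_q$, the $\dbar$-Neumann operator. The operator $N_q$ is compact exactly when $\Box$ has no essential spectrum, and compactness implies regularity up to the boundary, see \cite[Ch.4]{straube}. For a real function $f$ we write $\Lev f(v)=\sum f_{z_j\bar z_k}v_j\bar v_k$ for the complex Hessian and $\partial f(v)=\sum f_{z_j}v_j$.

A compact set $K\subset\C^n$ has {\em property $(P_q)$} if for every $A>0$ there is a $C^2$ function $\lambda$ on a neighbourhood of $K$ such that $0\leq\lambda\leq1$ and the sum of the $q$ smallest eigenvalues of $\Lev\lambda$ is at least $A$. Clearly $(P_q)$ implies $(P_{q+1})$. Catlin \cite{catlin} proved that $N_q$ is compact when $\partial\Omega$ has property $(P_q)$, see \cite[Ch.4]{straube} for this formulation. McNeal \cite{mcneal} replaced the bound on $\lambda$ by a bound on its gradient. The domain $\Omega$ has {\em property $(\widetilde P)$} if for every $A>0$ there is $\varphi\in C^2(\overline\Omega)$ such that, for all $v\in\C^n$,
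\begin{equation}\label{ptilde}
|\partial\varphi(v)|^2\leq\Lev\varphi(v)\ \text{ on }\overline\Omega,\qquad \Lev\varphi(v)\geq A|v|^2\ \text{ on }\partial\Omega .
\end{equation}
This follows from $(P_1)$, and McNeal showed that it still makes every $N_q$ compact.

Two questions have remained since then, see \cite{fs-survey, straube}. {\em Is Catlin's property necessary for compactness? Is McNeal's property really weaker than Catlin's?} Fu and Straube \cite{fs-convex} proved that on convex domains $N_q$ is compact if and only if $(P_q)$ holds. Christ and Fu \cite{christ-fu} proved the same equivalence, for $q=1$, on smoothly bounded Hartogs domains in $\C^2$, and showed that it fails for a Hartogs domain with non-smooth boundary. As far as we know, both questions have been open for smooth domains. We answer them in every dimension and every degree.

\begin{theorem}\label{thm1}
For every $n\geq2$ there is a bounded domain $\Omega\subset\C^n$, with $C^\infty$ boundary and a $C^\infty$ plurisubharmonic defining function, such that
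\begin{itemize}
\item[(i)] $\Omega$ has property $(\widetilde P)$, so that $N_q$ is compact for all $1\leq q\leq n$;
\item[(ii)] $\partial\Omega$ does not have property $(P_q)$ for any $1\leq q\leq n-1$;
\item[(iii)] the weakly pseudoconvex points of $\partial\Omega$ form a set of Hausdorff dimension $2n-2$.
\end{itemize}
\end{theorem}
The range in (ii) is the largest possible, since every smooth boundary has property $(P_n)$.

Our construction has a parallel in the spectral theory of minimal submanifolds. For a proper minimal immersion $\xi\colon M^m\to\R^\ell$, Bessa, Gimeno and Polymerakis \cite{bgp} used the test functions $u_r=(r^2-|\xi|^2)_+$ and a differential inequality for $\int u_r^2$ to obtain
\[
\inf\sigma_{ess}(M)\leq m\liminf_{r\to\infty}r^{-2}\log{\rm vol}(\{|\xi|<r\}).
\]
Now $\triangle u_r=-2m$ on the extrinsic ball, so $u_r/2m$ is the mean exit time from it. Their estimate thus says that a long exit time forces a small bottom of the spectrum, but only up to the logarithm of the volume. Complex submanifolds are minimal. For those lying close to $\partial\Omega$, Catlin's functions bound the mean exit time from above, whereas McNeal's functions bound the bottom of the spectrum from below. To separate the two properties we use complex submanifolds with fixed exit time and very large volume. We obtain them from Riemannian coverings, which preserve the exit time but, as Brooks \cite{brooks} showed, can raise the bottom of the spectrum.

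The test functions and differential inequality of \cite{bgp}, applied to a measure in place of a submanifold, give our second result directly. It supplies the lower bound in (iii). We denote by $\Haus^m$ the Hausdorff measure and by $\triangle_Tf$ the trace of the real Hessian of $f$ over a linear subspace $T$.

\begin{theorem}\label{thm2}
Let $1\leq m\leq\ell$ and let $\delta\in C^2(\R^\ell)$ have positive definite Hessian. Let $K\subset\{\delta\leq0\}$ be a compact set with $\Haus^m(K\cap\{\delta<0\})=0$. Then for every $A>0$ there is a $C^2$ function $\lambda$ on a neighbourhood of $K$ such that $0\leq\lambda\leq1$ and $\triangle_T\lambda\geq A$ for all $m$-planes $T$.
\end{theorem}
Taking $\delta=|x|^2-R^2$ with $R$ large, the theorem applies to any compact set with $\Haus^m(K)=0$. We give two consequences. Sibony \cite{sibony} and Boas \cite{boas} proved that $N_1$ is compact when the points of infinite type form an $\Haus^2$-null set. Zhang \cite{zhang} proved that $N_{n-1}$ is compact when the weakly pseudoconvex points form an $\Haus^{2n-2}$-null set.

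\begin{corollary}\label{cor1}
A compact set $K\subset\C^n$ with $\Haus^{2q}(K)=0$ has property $(P_q)$. If the boundary points of infinite type of a smoothly bounded pseudoconvex domain $\Omega$ form an $\Haus^{2q}$-null set, then $\partial\Omega$ has property $(P_q)$ and $N_q$ is compact.
\end{corollary}
A closed $q$-dimensional polydisc has finite $\Haus^{2q}$ measure and fails $(P_q)$, so the first assertion is sharp.

The limit set $\lim\xi$ of an immersion $\xi\colon M\to\R^\ell$ consists of the limits of $\xi$ along divergent sequences of $M$. Bessa, Jorge and Mari \cite{bjm} proved that a bounded minimal $m$-submanifold has discrete spectrum if its limit set, away from a strictly convex boundary, is null for the Hausdorff measure with gauge $t^2|\log t|$ when $m=2$, and $t^2$ when $m\geq3$. The gauge $t^m$ is enough.

\begin{corollary}\label{cor2}
Let $\delta$ be as in Theorem \ref{thm2} and let $\xi\colon M^m\to\{\delta<0\}\subset\R^\ell$ be a bounded minimal immersion. If $\Haus^m(\lim\xi\cap\{\delta<0\})=0$, then the Friedrichs extension of the Laplacian of $M$ has discrete spectrum.
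\end{corollary}

Several classical devices enter the proofs. Nested neighbourhoods of many-sheeted varieties go back to Wermer \cite{wermer}. Perturbing a Levi-flat piece by a small subharmonic function is familiar from the Hartogs examples in \cite{sibony, christ-fu}. Proposition \ref{covering} is the osculation method of Carath\'eodory and Koebe. In Theorem \ref{thm2}, the duality is in the spirit of the Jensen measures of \cite{sibony}, and the passage from monotonicity to density bounds follows Allard \cite{allard}.

\section{Proof of Theorem \ref{thm1}}
Let $d=n-1$, let $\D\subset\C$ be the unit disc and let $Q=\overline{\D}^{\,d}$. We use coordinates $(\zeta,\eta)\in\C^d\times\C$, write $\partial_i=\partial/\partial\zeta_i$, and abbreviate plurisubharmonic to psh.

For a holomorphic map $F\colon\D^d\to\C^n$ consider the Bloch seminorm
\[
\beta(F)=\max_{1\leq i\leq d}\ \sup_{\D^d}\ (1-|\zeta_i|^2)\,|\partial_iF| .
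\]
The Schwarz-Pick lemma gives
\begin{equation}\label{pick}
\beta(F)\leq\sup|F|.
\end{equation}
If $F$ is an immersion, let $\triangle_F$ be the Laplace-Beltrami operator of the induced metric on $\D^d$. For a smoothly bounded domain $D$ with $0\in D\Subset\D^d$, let $e_D$ solve $\triangle_Fe_D=-1$ in $D$ with $e_D=0$ on $\partial D$. The {\em mean exit time} of $F$ is
\[
\tau(F)=\sup_D e_D(0).
\]
It is the expected lifetime of the diffusion on $\D^d$ generated by $\triangle_F$ and started at $0$.

\begin{lemma}\label{exit}
Let $F\colon\D^d\to\C^n$ be a holomorphic immersion.
\begin{itemize}
\item[(a)] If holomorphic immersions $F_k$ converge to $F$ locally uniformly, then $\liminf\tau(F_k)\geq\tau(F)$.
\item[(b)] Let $S\subset\D\setminus\{0\}$ be finite, let $\pi\colon\D\to\D\setminus S$ be a holomorphic covering with $\pi(0)=0$, and let $\Pi(\zeta)=(\pi(\zeta_1),\ldots,\pi(\zeta_d))$. Then $\tau(F\circ\Pi)=\tau(F)$.
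\item[(c)] Let $\lambda$ be a $C^2$ function near $F(\D^d)$ with $0\leq\lambda\leq1$, and suppose that the $d$ smallest eigenvalues of $\Lev\lambda$ have sum at least $A>0$. Then $\tau(F)\leq1/(4A)$.
\end{itemize}
\end{lemma}
Proof: (a) Fix $D$ and $\varepsilon>0$, and let $e_{D,k}$ be the solution corresponding to $F_k$. The induced metrics converge smoothly on $\overline D$, so $\triangle_{F_k}e_D\geq-1-\varepsilon$ for large $k$. The maximum principle gives $e_D\leq(1+\varepsilon)e_{D,k}$, and (a) follows.

(b) The complement of $(\D\setminus S)^d$ in $\D^d$ is a finite union of closed submanifolds of real codimension two which do not contain $0$. Such a set is polar, so almost surely the diffusion never meets it, and removing it does not change the lifetime. For the metrics induced by $F\circ\Pi$ and $F$, the map $\Pi\colon\D^d\to(\D\setminus S)^d$ is a Riemannian covering. The diffusion on the covering is the lift of the diffusion on the base, and a lifted path is defined on the same time interval. Hence the lifetimes agree.

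(c) If $v_1,\ldots,v_d$ is a unitary basis of the tangent space of the immersion, then $\triangle_F(\lambda\circ F)=4\sum_i\Lev\lambda(v_i)\geq4A$. Thus $\lambda\circ F+4Ae_D$ is subharmonic in $D$ and at most $1$ on $\partial D$, which gives $4Ae_D(0)\leq1$. This proves Lemma \ref{exit}.

\vspace{2mm}

Fix a smooth convex function $\theta\colon\R\to\R$ with $\theta=0$ on $(-\infty,0]$ and $\theta'>0$ on $(0,\infty)$. The next fact is standard.

\begin{lemma}\label{sigma}
Let $Z\subset\C^n$ be compact and polynomially convex, and let $U\supset Z$ be open. There is a smooth psh function $\sigma$ on $\C^n$ which vanishes near $Z$ and is strictly psh on $\C^n\setminus U$.
\end{lemma}
Proof: For $x\notin U$ choose a polynomial $p$ with $|p|<1$ on $Z$ and $|p(x)|>1$. For small $c>0$, the function $|p|^2+c|z|^2-1$ is strictly psh, negative on $Z$, and positive both near $x$ and outside a compact set. Hence there are finitely many such functions $f_i$ for which the sets $\{f_i>0\}$ cover $\C^n\setminus U$. Take $\sigma=\sum_i\theta(f_i)$. This proves Lemma \ref{sigma}.

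\vspace{2mm}

By a {\em flat pair} $(\rho,\Phi)$ we mean a smooth psh function $\rho$ on $\C^n$ together with an injective holomorphic map $\Phi$ from a neighbourhood of $Q\times\{0\}$ into $\C^n$, such that
\[
\rho\circ\Phi={\rm Re}\,\eta\ \text{ near }Q\times\{0\}
\]
and $\Phi(Q\times\{0\})$ is polynomially convex. We always write $F=\Phi(\cdot,0)$ and $Z=F(Q)$, with the same indices or primes as $\Phi$.

Our first flat pair is
\[
\rho_0(z)={\rm Re}\,z_n+\theta(|z|^2-n),\qquad\Phi_0={\rm id}.
\]
The function $\rho_0$ is convex, tends to infinity and takes negative values. So $0$ is a regular value and $\Omega_0=\{\rho_0<0\}$ is a smoothly bounded convex domain. Fix an open ball $B\supset\overline\Omega_0$ and let $\|\cdot\|_k$ be the norm of $C^k(\overline B)$. Fix also $\varepsilon_0>0$ so small that any smooth $\rho$ with $\|\rho-\rho_0\|_1\leq\varepsilon_0$ is positive on $\partial B$ and is a defining function of a domain $\{z\in B\colon\rho(z)<0\}$ diffeomorphic to $\Omega_0$.

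A small Bloch seminorm yields the functions needed for $(\widetilde P)$.

\begin{lemma}\label{barta}
If $(\rho,\Phi)$ is a flat pair with $\beta(F)<b$, then there is a smooth function $w<0$ on a neighbourhood of $Z$ such that
\[
\Lev w(v)\geq(2nb)^{-2}\,|w|\,|v|^2\quad\text{for all }v\in\C^n .
\]
\end{lemma}
Proof: Choose $s>1$ close to $1$ and $t$ large, so that on a neighbourhood of $Q\times\{0\}$
\[
(s^2-|\zeta_i|^2)|\partial_i\Phi|<b,\qquad|\partial_\eta\Phi|<bt,\qquad|\zeta_i|<s,\qquad t|\eta|<1 .
\]
On this neighbourhood let $f=t^2|\eta|^2-\sum_i\log(s^2-|\zeta_i|^2)$. For $y\in\C^n$ set $x_i=s|y_i|/(s^2-|\zeta_i|^2)$ for $i\leq d$, and $x_n=t|y_n|$. Then
\[
\Lev f(y)=\sum_{i=1}^nx_i^2,\qquad|\partial f(y)|\leq\sum_{i=1}^nx_i,\qquad|d\Phi(y)|\leq b\sum_{i=1}^nx_i .
\]
Hence $|\partial f(y)|^2\leq n\Lev f(y)$ and $|d\Phi(y)|^2\leq nb^2\Lev f(y)$. Define $w$ by $w\circ\Phi=-e^{-f/(2n)}$. For $v=d\Phi(y)$ we get
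\[
\frac{\Lev w(v)}{|w|}=\frac{\Lev f(y)}{2n}-\frac{|\partial f(y)|^2}{4n^2}\geq\frac{\Lev f(y)}{4n}\geq\frac{|v|^2}{4n^2b^2}.
\]
This proves Lemma \ref{barta}.

\vspace{2mm}

We now want to replace the polydisc $Z\subset\{\rho=0\}$ by a large piece of a covering, while changing $\rho$ very little. Call a continuous map $G\colon Q\to Q$ {\em attainable} if for every flat pair $(\rho,\Phi)$, every $k$ and every $\varepsilon>0$ there is a flat pair $(\rho',\Phi')$ such that
\[
\rho'-\rho\ \text{ is psh},\qquad\|\rho'-\rho\|_k<\varepsilon,\qquad\sup_Q|F'-F\circ G|<\varepsilon .
\]
Applying the definition twice shows that compositions of attainable maps are attainable. Uniform limits of attainable maps are attainable because $F$ is uniformly continuous on $Q$.

Let $\mathcal G$ be the set of holomorphic maps $g\colon\D\to\D$ with $g(0)=0$ such that, for all $0<r<1$ and $1\leq i\leq d$, the map which replaces $\zeta_i$ by $g(r\zeta_i)$ and keeps the other coordinates is attainable. Then $\mathcal G$ is closed under locally uniform limits. It is also closed under composition, since $g_1(sg_2(rz))\to g_1(g_2(rz))$ uniformly on $\overline\D$ as $s\to1^-$.

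For $a\in\D\setminus\{0\}$, the set $W_a=\{z\in\C\colon a(1-e^z)\in\D\}$ has the form $\{{\rm Re}\,z<c({\rm Im}\,z)\}$ with $c$ continuous. Thus it is simply connected. Let $h_a\colon\D\to W_a$ be a Riemann map with $h_a(0)=0$. Then
\[
\pi_a=a(1-e^{h_a})
\]
is a universal covering map of $\D\setminus\{a\}$ with $\pi_a(0)=0$. Comparing the hyperbolic metrics of the disc and of the punctured disc gives
\begin{equation}\label{kappa}
|\pi_a'(0)|=\kappa(|a|),\qquad\kappa(t)=\frac{2t\log(1/t)}{1-t^2}.
\end{equation}
The function $\kappa$ is continuous and less than $1$ on $(0,1)$, and it tends to $0$ as $t\to0$.

\begin{lemma}\label{puncture}
For every $a\in\D\setminus\{0\}$ we have $\pi_a\in\mathcal G$.
\end{lemma}
Proof: We treat the coordinate $\zeta_1$, the others being identical. Fix $0<r<1$ and put $g(z)=\pi_a(rz)$ and $h(z)=h_a(rz)$. Near $\overline\D$ the function $h$ is injective, $g'\neq0$, and $\log|1-g/a|={\rm Re}\,h$.

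Since $a\notin g(\overline\D)$, there is a smooth subharmonic function $u$ on $\C$ which equals $\log|1-z/a|$ near $g(\overline\D)$. Indeed, compose $\log|1-z/a|$ with a smooth convex function that is constant near $-\infty$ and is the identity on a sufficiently large half-line.

Let $(\rho,\Phi)$ be a flat pair, with $\Phi$ defined on the open set $O$. Choose $\chi\in C_0^\infty(\Phi(O))$ equal to $1$ on an open set $U\supset Z$, and let $\sigma$ be given by Lemma \ref{sigma}. Regarding $\zeta_1$ as a holomorphic function on $\Phi(O)$, set
\[
\psi=\chi\,u(\zeta_1)+C\sigma .
\]
This function is psh on $U$ and outside ${\rm supp}\,\chi$. On the compact set ${\rm supp}\,\chi\setminus U$ the function $\sigma$ is strictly psh. So $\psi$ is psh on $\C^n$ for large $C$. On a neighbourhood $O'\subset O$ of $Q\times\{0\}$ we have both $\rho\circ\Phi={\rm Re}\,\eta$ and $\psi\circ\Phi=u(\zeta_1)$.

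For $\varepsilon>0$ define
\[
H_\varepsilon(\zeta,\eta)=\big(g(\zeta_1),\zeta_2,\ldots,\zeta_d,\ \eta-\varepsilon h(\zeta_1)\big),
\]
\[
\rho_\varepsilon=\rho+\varepsilon\psi,\qquad\Phi_\varepsilon=\Phi\circ H_\varepsilon .
\]
For small $\varepsilon$, the map $H_\varepsilon$ sends a neighbourhood of $Q\times\{0\}$ into $O'$, and near $Q\times\{0\}$
\[
\rho_\varepsilon\circ\Phi_\varepsilon={\rm Re}\,\eta-\varepsilon\,{\rm Re}\,h(\zeta_1)+\varepsilon\,u(g(\zeta_1))={\rm Re}\,\eta .
\]
The map $H_\varepsilon$ is locally biholomorphic because $g'\neq0$. It is injective on the compact set $Q\times\{0\}$ because $h$ is injective. Therefore $\Phi_\varepsilon$ is injective on some neighbourhood of $Q\times\{0\}$.

It remains to check polynomial convexity. The set $Y=H_\varepsilon(Q\times\{0\})$ is the graph of the entire function $\zeta_1=a(1-e^{-\eta/\varepsilon})$ over the product of $\overline{\D}^{\,d-1}$ with the closed Jordan domain $-\varepsilon h(\overline\D)$. Hence $Y$ is polynomially convex. Since $Z$ is polynomially convex, it has a compact polynomially convex neighbourhood $X\subset\Phi(O)$. For small $\varepsilon$ the set $Z_\varepsilon=\Phi(Y)$, and hence its polynomial hull, lies in $X$. If $x\in X\setminus Z_\varepsilon$, there is a polynomial $p$ with $|p(\Phi^{-1}(x))|>\max_Y|p|$. By the Oka-Weil theorem, $p\circ\Phi^{-1}$ is a uniform limit of polynomials on $X$, so $x$ is not in the hull of $Z_\varepsilon$.

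Thus $(\rho_\varepsilon,\Phi_\varepsilon)$ is a flat pair for all small $\varepsilon$. As $\varepsilon\to0$ we have $\|\rho_\varepsilon-\rho\|_k\to0$ for each $k$, and $F_\varepsilon\to F(g(\zeta_1),\zeta_2,\ldots,\zeta_d)$ uniformly on $Q$. This proves Lemma \ref{puncture}.

\vspace{2mm}

Although each step unwinds only one puncture, finitely many steps approximate a universal covering.

\begin{proposition}\label{covering}
For every non-empty finite set $S\subset\D\setminus\{0\}$, the class $\mathcal G$ contains a universal covering map $\pi\colon\D\to\D\setminus S$.
\end{proposition}
Proof: Let $p\colon\D\to\D\setminus S$ be a holomorphic universal covering with $p(0)=0$. Put $g_0={\rm id}$. Given $g_k$, the set $g_k^{-1}(S)$ is closed in $\D$ and does not contain $0$. If it is not empty, let $a_k$ be one of its points of least modulus and put $g_{k+1}=g_k\circ\pi_{a_k}$. By Lemma \ref{puncture}, $g_k\in\mathcal G$ for $k\geq1$.

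We claim that $p=g_k\circ f_k$ for some holomorphic $f_k\colon\D\to\D$ with $f_k(0)=0$. This is clear for $k=0$. If it holds for $k$, then $f_k$ omits $a_k$, because $p$ omits $S$. So $f_k$ lifts through $\pi_{a_k}$, which gives $f_{k+1}$. The Schwarz lemma and \eqref{kappa} now yield
\[
0<|p'(0)|\leq|g_k'(0)|=\prod_{i<k}\kappa(|a_i|).
\]
If the process stops at $g_k$, let $\pi=g_k$. Otherwise this inequality forces $\kappa(|a_k|)\to1$, hence $|a_k|\to1$, and we let $\pi$ be a locally uniform limit of a subsequence of $(g_k)$. This limit is not constant and $g_k$ omits $S$ on $\{|z|<|a_k|\}$, so $\pi$ omits $S$ by Hurwitz's theorem.

In both cases $\pi\in\mathcal G$ maps $\D$ into $\D\setminus S$ and $|\pi'(0)|\geq|p'(0)|$. Lifting through $p$, we write $\pi=p\circ f$ with $f(0)=0$ and $|f'(0)|\geq1$. By the Schwarz lemma $f$ is a rotation. This proves Proposition \ref{covering}.

\vspace{2mm}

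We can now build the domain. Let $U_0=B$ and $\tau_0=\tau(F_0)/2\in(0,\infty)$. For $j\geq1$ we construct flat pairs $(\rho_j,\Phi_j)$ and open sets $U_j$ such that
\begin{itemize}
\item[(A)] $\rho_j-\rho_{j-1}$ is psh and $\|\rho_j-\rho_{j-1}\|_j<2^{-j}\varepsilon_0$;
\item[(B)] $Z_j\subset U_j\Subset U_{j-1}$, and $\rho_j$ is strictly psh outside $U_j$;
\item[(C)] $\tau(F_j)>\tau_0$;
\item[(D)] there is a smooth function $w_j<0$ on $U_j$ with $\Lev w_j(v)\geq j|w_j||v|^2$;
\item[(E)] $U_j$ is covered by finitely many balls whose radii satisfy $\sum_i r_i^{2d+1/j}<1/j$.
\end{itemize}
The inductive step uses only $Z_{j-1}\subset U_{j-1}$ and $\tau(F_{j-1})>\tau_0$, which hold for $j=1$. Let
\[
b=\frac1{2n\sqrt j},\qquad\Lambda=\max_i\max_Q|\partial_iF_{j-1}| .
\]
By Bloch's theorem there is an absolute constant $c_0>0$ such that the image of any holomorphic $f\colon\D\to\C$ contains a disc of radius $c_0(1-|z|^2)|f'(z)|$, for each $z\in\D$. Choose a non-empty finite set $S\subset\D\setminus\{0\}$ so that $\D\setminus S$ contains no disc of radius $c_0b/(2\Lambda)$. The covering $\pi$ of Proposition \ref{covering} then satisfies $(1-|z|^2)|\pi'(z)|\leq b/(2\Lambda)$.

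For $0<r<1$ the map $\Pi_r(\zeta)=(\pi(r\zeta_1),\ldots,\pi(r\zeta_d))$ is a composition of $d$ attainable maps. The map $F_{j-1}\circ\Pi_r$ is an immersion which sends $Q$ into $Z_{j-1}$, and
\[
\beta(F_{j-1}\circ\Pi_r)\leq b/2 .
\]
By parts (a) and (b) of Lemma \ref{exit}, we may fix $r$ so close to $1$ that $\tau(F_{j-1}\circ\Pi_r)>\tau_0$.

Since $\Pi_r$ is attainable, there is a flat pair $(\rho',\Phi_j)$ such that $\rho'-\rho_{j-1}$ is psh, $\|\rho'-\rho_{j-1}\|_j<2^{-j-1}\varepsilon_0$, and $F_j$ is as close to $F_{j-1}\circ\Pi_r$ on $Q$ as we wish. By \eqref{pick} and Lemma \ref{exit}(a), we can arrange that
\[
Z_j\subset U_{j-1},\qquad\beta(F_j)<b,\qquad\tau(F_j)>\tau_0 .
\]
Lemma \ref{barta} gives $w_j$ near $Z_j$, and $\Haus^{2d+1/j}(Z_j)=0$. Hence a sufficiently small neighbourhood $U_j\Subset U_{j-1}$ of $Z_j$ satisfies (D) and (E). Finally, take $\sigma$ from Lemma \ref{sigma} for $Z_j$ and $U_j$, and let $\rho_j=\rho'+t\sigma$ with $t>0$ small. Since $\sigma$ vanishes near $Z_j$, the pair $(\rho_j,\Phi_j)$ is flat, and (A) and (B) hold. This completes the induction.

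\vspace{2mm}

By (A), the functions $\rho_j$ converge in $C^\infty(\overline B)$ to a psh function $\rho$ with $\|\rho-\rho_0\|_1\leq\varepsilon_0$. Set
\[
\Omega=\{z\in B\colon\rho(z)<0\},\qquad K=\bigcap_j\overline U_j=\bigcap_jU_j .
\]
Then $\Omega$ is a smoothly bounded domain with psh defining function $\rho$. Each $\rho-\rho_j$ is psh, so (B) shows that $\rho$ is strictly psh on $B\setminus K$.

To prove (i), fix $j$ and choose $\chi\in C_0^\infty(U_j)$ with $0\leq\chi\leq1$ and $\chi=1$ on an open set $V\supset K$. The function $w=\chi w_j-(1-\chi)$ is smooth and negative on $\C^n$. For large $C$, the function $f=w+C\rho$ satisfies
\[
\Lev f(v)\geq j\,|w|\,|v|^2\quad\text{on }\overline\Omega .
\]
Indeed, on $V$ this follows from (D), and on the compact set $\overline\Omega\setminus V$ the function $\rho$ is strictly psh. Moreover $f<0$ on $\overline\Omega$ and $f=w$ on $\partial\Omega$. Thus $\varphi=-\log(-f)$ is smooth on $\overline\Omega$, and the identity
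\[
\Lev\varphi(v)=\frac{\Lev f(v)}{|f|}+|\partial\varphi(v)|^2
\]
gives \eqref{ptilde} with $A=j$. So $\Omega$ has property $(\widetilde P)$, and every $N_q$ is compact by McNeal's theorem \cite{mcneal}, \cite[Ch.4]{straube}.

To prove (ii), it is enough to exclude $(P_d)$. Suppose that $\lambda$ is a function as in the definition of $(P_d)$, on a neighbourhood $V$ of $\partial\Omega$, with $A=1/\tau_0$. Since $\rho_j=0$ on $Z_j\subset B$ and $\rho_j\to\rho$ uniformly on $\overline B$, we have $Z_j\subset V$ for large $j$. Lemma \ref{exit}(c) then gives $\tau(F_j)\leq\tau_0/4$, which contradicts (C).

To prove (iii), observe that the weakly pseudoconvex points lie in $K$, and that (E) gives $\Haus^s(K)=0$ for every $s>2d$. On the other hand, these points include all points of infinite type. So they have positive $\Haus^{2d}$ measure, by (ii) and Corollary \ref{cor1}, which is proved independently in the next section. This establishes Theorem \ref{thm1}.

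\section{Proof of Theorem \ref{thm2}}
Let $X$ be the product of the compact set $K$ with the Grassmannian of $m$-planes in $\R^\ell$. For $f\in C^2(\R^\ell)$ we regard $\triangle_Tf(x)$ as a continuous function of $(x,T)\in X$. Closed balls are denoted by $B_p(r)$. The test functions of \cite{bgp} give the following.

\begin{lemma}\label{density}
Let $V$ and $\nu$ be finite positive Borel measures on $X$ and $K$ respectively, such that
\begin{equation}\label{dual}
\left|\int_X\triangle_Tf\,dV\right|\leq\int_K|f|\,d\nu\quad\text{for all }f\in C^2(\R^\ell).
\end{equation}
Then the projection $\mu$ of $V$ to $K$ vanishes on every $\Haus^m$-null set.
\end{lemma}
Proof: By the Besicovitch differentiation theorem, for $\mu$-almost every $p\in{\rm supp}\,\mu$ the ratio $\nu(B_p(s))/\mu(B_p(s))$ has a finite limit as $s\to0$. Fix such a point $p$. There is then $C=C(p)$ with
\begin{equation}\label{ratio}
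\nu(B_p(s))\leq C\mu(B_p(s))\quad\text{for all }s>0.
\end{equation}
For $r>0$ let $u_r(x)=(r^2-|x-p|^2)_+$ and $I(r)=\int u_r^2\,d\mu>0$, so that $I'(r)=4r\int u_r\,d\mu$. The function $u_r^3$ is of class $C^2$. Writing $(x-p)^T$ for the orthogonal projection of $x-p$ to $T$, we have
\[
\triangle_Tu_r^3=-6m\,u_r^2+24\,u_r|(x-p)^T|^2\leq-6(m+4)\,u_r^2+24\,r^2u_r .
\]
The superlevel sets of $u_r^2$ are balls centred at $p$, so \eqref{ratio} gives $\int u_r^2\,d\nu\leq CI(r)$. Using \eqref{dual}, we obtain
\[
6rI'(r)-6(m+4)I(r)\geq\int_X\triangle_Tu_r^3\,dV\geq-\int u_r^3\,d\nu\geq-Cr^2I(r).
\]
Therefore $e^{Cr^2/12}\,r^{-m-4}I(r)$ is non-decreasing, and in particular bounded on $(0,1]$. Since $I(r)\geq\frac9{16}r^4\mu(B_p(r/2))$ and $\mu$ is finite, it follows that $\sup_{s>0}s^{-m}\mu(B_p(s))<\infty$.

Thus $\mu$ is concentrated on the union of the sets
\[
K_i=\{p\in K\colon\mu(B_p(s))\leq i\,s^m\text{ for all }s>0\},\qquad i\in\mathbb N .
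\]
If $\Haus^m(E)=0$ and $\varepsilon>0$, then $E\cap K_i$ can be covered by balls centred in $K_i$ whose radii satisfy $\sum_ks_k^m<\varepsilon$. Hence $\mu(E\cap K_i)\leq i\varepsilon$, and so $\mu(E)=0$. This proves Lemma \ref{density}.

\vspace{2mm}

Fix $A>0$. It suffices to find $f\in C^2(\R^\ell)$ with $|f|<1$ on $K$ and $\triangle_Tf>2A$ on $X$, for then $\lambda=(1+f)/2$ has the required properties near $K$. Assume that no such $f$ exists. Then the linear subspace $\{(f|_K,\triangle_Tf)\colon f\in C^2(\R^\ell)\}$ of $C(K)\times C(X)$ does not meet the open convex set
\[
\mathcal O=\{(a,b)\colon|a|<1\text{ on }K,\ b>2A\text{ on }X\}.
\]
By the theorems of Hahn-Banach and Riesz, there are finite signed measures $\alpha$ on $K$ and $V$ on $X$ such that $\int a\,d\alpha+\int b\,dV$ vanishes on the subspace and is positive on $\mathcal O$. Taking $a=0$ and $b=2A+1+tb_0$, with arbitrary $t\geq0$ and $b_0\geq0$, shows that $V$ is positive and non-zero. Thus \eqref{dual} holds with $\nu=|\alpha|$, and Lemma \ref{density} gives $\mu(K\cap\{\delta<0\})=0$.

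Next let $c=\min_X\triangle_T\delta>0$. For $t>0$ we have $\triangle_Te^{t\delta}\geq ct\,e^{t\delta}$ on $X$ and $e^{t\delta}\leq1$ on $K$. So \eqref{dual} gives
\[
ct\,\mu(K\cap\{\delta=0\})\leq\nu(K).
\]
Letting $t\to\infty$, we conclude that $\mu=0$, which contradicts $V\neq0$. This establishes Theorem \ref{thm2}.

\vspace{2mm}

We turn to the corollaries. If $T\subset\C^n$ is a complex $q$-plane with unitary basis $v_1,\ldots,v_q$, then $\triangle_T\lambda=4\sum_i\Lev\lambda(v_i)$. Hence Theorem \ref{thm2} with $m=2q$ shows that compact $\Haus^{2q}$-null sets have property $(P_q)$. For the second assertion we use two known facts. The points of finite type form an open subset of $\partial\Omega$ whose compact subsets have property $(P_1)$, see \cite{dangelo, catlin, catlin87}. A compact set which is a countable union of compact sets with property $(P_q)$ has property $(P_q)$, see \cite{sibony} and \cite[Ch.4]{straube}. Now $\partial\Omega$ is the union of the compact set of points of infinite type and countably many compact sets of points of finite type. So it has property $(P_q)$, and $N_q$ is compact by Catlin's theorem. This proves Corollary \ref{cor1}.

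\vspace{2mm}

Finally, let $\xi$ be as in Corollary \ref{cor2}. Apply Theorem \ref{thm2} to the compact set $\lim\xi$, obtaining $\lambda$ on an open set $U\supset\lim\xi$. Since $\xi$ is bounded, $M\setminus\xi^{-1}(U)$ is compact. On $\xi^{-1}(U)$ the function $w=2-\lambda\circ\xi$ takes values in $[1,2]$, and by minimality $-\triangle_Mw\geq A\geq Aw/2$. Barta's inequality gives
\[
\int_M|{\rm grad}\,f|^2\geq\frac A2\int_Mf^2\quad\text{for all }f\in C_0^\infty(\xi^{-1}(U)).
\]
The bottom of the essential spectrum is the supremum of the bottoms of the Dirichlet spectra of complements of compact sets (Persson's formula, see \cite{bjm}). Hence $\inf\sigma_{ess}(M)\geq A/2$ for every $A$. This proves Corollary \ref{cor2}.

\end{document}
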